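\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\eps}{\varepsilon}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title[Walsh--Fourier series beyond $L\log L$]{Pointwise convergence of UMD-valued Walsh--Fourier series beyond $L\log L$}
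\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Walsh--Fourier series of every $f\in L\log L(0,1;X)$ converges almost everywhere, for an arbitrary UMD space $X$. The same holds, with a weak type bound for the maximal partial sum operator, in the strictly larger class $L\log L\,\exp(-c\sqrt{\log\log L})$, where $c>0$ depends on the martingale cotype of $X$. The main step is a sublinear bound for the number of jumps in a family of martingales indexed by the characters of $\F_2^n$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Walsh--Fourier series of functions that take values in a Banach space $X$ and are only slightly better than integrable. For scalar functions in $L^2$, almost everywhere convergence is Billard's counterpart \cite{Billard} of Carleson's theorem \cite{Carleson}. In the vector-valued setting there are two questions: which spaces $X$ are allowed, and how much integrability is needed.

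The first question goes back to Rubio de Francia \cite{RdF}, who treated trigonometric series in UMD lattices. Weisz \cite{Weisz} treated Walsh series in UMD spaces with an unconditional basis. Hyt\"onen and Lacey \cite{HL} proved convergence for $f\in L^p(0,1;X)$, $1<p<\infty$, whenever $X$ is a complex interpolation space between a UMD space and a Hilbert space. Chang, Jiao, Os\k{e}kowski and Wu \cite{CJOW} recently removed the interpolation hypothesis, and showed that convergence in this range characterizes UMD. Di Plinio \cite{DP} obtained the trigonometric theorem in every UMD space.

The second question has a long history for scalar functions. Sj\"olin \cite{Sjolin} reached $L\log L\log\log L$. Antonov \cite{Antonov} reached $L\log L\log\log\log L$ for trigonometric series, and Sj\"olin and Soria \cite{SS} did so for Walsh series. The triple logarithm was removed for scalar trigonometric series in the recent preprint \cite{OpenAI}, which proves convergence in $L\log L$. In the other direction, Bochkarev \cite{Bochkarev} constructed divergent Walsh series in $L\psi(L)$ whenever $\psi(u)=o(\sqrt{\log u})$.

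Here we prove convergence of Walsh--Fourier series in $L\log L$, and in a strictly larger Orlicz class, for every UMD space. This contains the convergence theorems of \cite{HL} and \cite{CJOW}.

To describe the method, suppose that $\|f\|_1\le1$ and $\|f\|_\infty\le2^H$. Each partial sum is a martingale transform of a modulation of $f$, and about $2^{O(H)}$ modulations matter at a typical point. Since bounded martingales have exponentially integrable transforms, the partial sums are $O(H)$ on most of the interval. This is the classical bound. It can be attained only if the modulated martingales make about $H$ jumps of a definite size, and we show that they make far fewer.

Several ideas are borrowed. Controlling the input through the entropy of auxiliary labels, and charging the choice of frequency separately, is the strategy of \cite{OpenAI}; no result of that paper is used. The application of the polynomial Freiman--Ruzsa theorem \cite{GGMT} to large spectra follows the work on approximate duality \cite{BLR} and the flattening method of \cite{BG}. A rapid mixing theorem of the kind proved in Section~\ref{sec:spectrum} is also used in \cite{LEE}. The splitting into spread pieces is modelled on the partitions in \cite{GPW}, and the searches of Section~\ref{sec:increment} on the set disjointness protocol of \cite{BFS}. Section~\ref{sec:rank} is a martingale form of Chang's lemma \cite{Chang}. The gain itself comes from a flag of subspaces whose total growth decreases geometrically from one level to the next (Lemma~\ref{lem:flag}).

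We do not determine the optimal Orlicz class. In particular, we have not been able to decide whether, for a given UMD space or even for the scalars, $L(\log L)^\alpha$ suffices for some $\alpha<1$.

\section{Main results and preliminaries}

For $x\in[0,1)$ let $r_i(x)=(-1)^{\lfloor2^{i+1}x\rfloor}$, and for $N=\sum_iN_i2^i$ with $N_i\in\{0,1\}$ let $w_N=\prod_ir_i^{N_i}$. The norms of $X$ and $X^*$ are written $|\cdot|$. For $f\in L^1(0,1;X)$ put
\[
 S_Nf=\sum_{m<N}\langle f,w_m\rangle w_m,\qquad S^*f=\sup_N|S_Nf|.
\]
For $c>0$, $t\ge1$ and $u\ge0$, define
\[
 \varphi_c(t)=t\,e^{-c\sqrt{\log t}},\qquad \Psi_c(u)=u\,\varphi_c(\log(e+u)).
\]

\begin{theorem}\label{thm:main}
For every UMD space $X$ there are $c>0$ and $C<\infty$ with the following property. If $f\in L^1(0,1;X)$ and $\int_0^1\Psi_c(|f|)<\infty$, then $S_Nf(x)\to f(x)$ for almost every $x$, and
\[
 \|S^*f\|_{L^{1,\infty}(0,1)}\le C\Big(1+\int_0^1\Psi_c(|f|)\Big).
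\]
In particular, this applies to all $f\in L\log L(0,1;X)$. If $X$ has martingale cotype $q$, one can take $c$ to be an absolute multiple of $1/q$.
\end{theorem}

\begin{corollary}\label{cor:growth}
With the same $c$, every $f\in L^1(0,1;X)$ satisfies
\[
 |S_Nf(x)|=o\big(\log N\,e^{-c\sqrt{\log\log N}}\big)\qquad\text{for almost every }x.
\]
\end{corollary}

By complexification we may assume that $X$ is complex. Constants denoted by $C$ depend only on $X$ and may change from line to line.

Let $\cD_k$ be generated by the dyadic intervals of length $2^{-k}$, with conditional expectation $\E_k$. Write $F_k^N=\E_k(fw_N)$ and $dF^N_k=F_k^N-F_{k-1}^N$. Sorting the indices $m<N$ by the highest digit in which they differ from $N$ gives
\begin{equation}\label{eq:transform}
 S_Nf=w_N\sum_{k\ge1}N_{k-1}\,dF_k^N.
\end{equation}
A \emph{tile} is a dyadic rectangle $P=I_P\times\omega_P$ of area one, and $P\le P'$ means that $I_P\subseteq I_{P'}$ and $\omega_P\supseteq\omega_{P'}$. Intersecting tiles are comparable. If $|I_P|=2^{-k}$, then $|F_k^N(x)|$ has the same value $s(P)$ at all $(x,N)\in P$. In terms of the $L^2$-normalized wave packet $w_P$, this value is $|I_P|^{-1/2}|\langle f,w_P\rangle|$.

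We use three facts about UMD spaces. First, $X$ has martingale cotype $q$ for some $q\in[2,\infty)$, see \cite{Pisier}. This means that $X$-valued martingales satisfy
\begin{equation}\label{eq:cotype}
 \sum_k\E|M_k-M_{k-1}|^q\le C\sup_k\E|M_k|^q.
\end{equation}
By duality, $X^*$-valued martingale differences with $|g_i|\le1$ satisfy
\begin{equation}\label{eq:type}
 \E|g_1+\dots+g_t|\le C_X\,t^{1-1/q},
\end{equation}
where we fix $C_X\ge1$. Second, dyadic martingale transforms map $L^\infty(X)$ to dyadic $\mathrm{BMO}(X)$. By the John--Nirenberg and Doob inequalities, a dyadic martingale with $g_0=0$ and $|g_k|\le1$ therefore satisfies
\begin{equation}\label{eq:JN}
 \E\exp\Big(\frac1C\max_{a\le b}\Big|\sum_{a<k\le b}\epsilon_k\,dg_k\Big|\Big)\le e
 \qquad(\epsilon_k\in\{0,1\}).
\end{equation}
Third, by \cite[Section~3]{CJOW} there is $q_1<\infty$ such that every finite family $\mathbf P$ of pairwise disjoint tiles satisfies
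\begin{equation}\label{eq:bessel}
 \sum_{P\in\mathbf P}|I_P|\,s(P)^{q_1}\le C\|f\|_{q_1}^{q_1}.
\end{equation}

Most of the proof takes place in the following model. Let $G=\F_2^n$ and $\chi_\xi(z)=(-1)^{\xi\cdot z}$. A \emph{system of rank $n$} consists of a finite probability space $(\Omega,\Pb)$, a finite filtration $(\cF_k)$, and random variables $Z:\Omega\to G$ and $U:\Omega\to X$ with $|U|\le1$. Its martingales are
\[
 M_k^\xi=\E\big(U\chi_\xi(Z)\,\big|\,\cF_k\big),\qquad\xi\in G.
\]

For a $\sigma$-algebra $\cA$ and a random variable $\theta$, let $\cA\vee\theta$ be the $\sigma$-algebra they generate. Let $\Ent(\theta|\cA)$ be the entropy, in bits, of the conditional law of $\theta$. It is an $\cA$-measurable function.

\begin{lemma}\label{lem:transfer}
Let $\cA\subseteq\cB\subseteq\cB'$, and let $\delta$ be the $\ell^1$ distance between the conditional laws of $\theta$ given $\cA$ and given $\cB$. Then
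\begin{equation}\label{eq:pinsker}
 \E\big(\tfrac12\delta^2+\Ent(\theta|\cB)\,\big|\,\cA\big)\le\Ent(\theta|\cA),
\end{equation}
and every $X$-valued $g$ with $|g|\le1$ satisfies
\begin{equation}\label{eq:transfer}
 |\E(g|\cB)-\E(g|\cA)|\le\delta+\E\big(|\E(g|\cB')-\E(g|\cA\vee\theta)|\,\big|\,\cB\big).
\end{equation}
\end{lemma}

\begin{proof}
The mean loss of entropy is the mean relative entropy of the two laws, so \eqref{eq:pinsker} is Pinsker's inequality. On each atom of $\cA$, the function $g'=\E(g|\cA\vee\theta)$ depends only on $\theta$ and is bounded by one. Hence $|\E(g'|\cB)-\E(g'|\cA)|\le\delta$. Since $\E(g'|\cA)=\E(g|\cA)$, what remains is $\E(\E(g|\cB')-g'\,|\,\cB)$.
\end{proof}

\section{The spectrum of a spread measure}\label{sec:spectrum}

A probability measure $\mu$ on a finite affine space over $\F_2$ is \emph{$(\lambda,\kappa)$-spread} if
\[
 \mu(\Pi)\le2^{\kappa-\lambda\codim\Pi}\qquad\text{for every affine subspace }\Pi.
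\]
On $\F_2^m$, this property passes to convolution powers and to images in quotient spaces.

\begin{proposition}\label{prop:spectrum}
There is an absolute constant $C_0\ge2$ such that the following holds. Let $0<\lambda\le1/10$ and $0<\eps\le1$. Let $\mu$ be $(\lambda,2)$-spread on $\F_2^m$, and let $u:\F_2^m\to X$ satisfy $|u|\le1$. Then
\[
 \#\Big\{\xi:\Big|\sum_z\mu(z)u(z)\chi_\xi(z)\Big|>\eps\Big\}\le2^{\lambda m+C\eps^{-q}\lambda^{-C_0}}.
\]
\end{proposition}

We need two results from additive combinatorics.
\begin{itemize}
\item The weighted Balog--Szemer\'edi--Gowers theorem \cite[Lemma~1.4.1]{Tao}. If $\mu$ is a probability measure on $\F_2^m$ with $\|\mu*\mu\|_2\ge K^{-1}\|\mu\|_2$, where $K\ge2$, then some set $A$ has $|A+A|\le K^{O(1)}|A|$, $|A|\le K^{O(1)}\|\mu\|_2^{-2}$ and $\mu(A)\ge K^{-O(1)}$. The implied constants are absolute.
\item The polynomial Freiman--Ruzsa theorem \cite[Theorem~1.2]{GGMT}. A nonempty set $A\subseteq\F_2^m$ with $|A+A|\le K|A|$ is covered by at most $2K^{12}$ cosets of a subspace of cardinality at most $|A|$.
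\end{itemize}
Put $\hat\mu(\xi)=\sum_z\mu(z)\chi_\xi(z)$ and
\[
 \Delta(\mu)=\log_2\big(2^m\|\mu\|_2^2\big)=\log_2\sum_\xi|\hat\mu(\xi)|^2\in[0,m].
\]

\begin{lemma}\label{lem:flatten}
There is an absolute $\alpha\in(0,\frac12]$ such that, if $\mu$ is $(\lambda,\kappa)$-spread on $\F_2^m$ with $\lambda\le1$ and $\kappa\ge2$, then $\Delta(\mu^{*2^j})\le(1-\alpha\lambda)^jm+j\kappa$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Let $t=\Delta(\mu)-\Delta(\mu*\mu)\ge0$. The two theorems, starting from $K=2^{t+1}$, give an affine subspace $\Pi$ with
\[
 \mu(\Pi)\ge2^{-C_1(t+1)},\qquad\codim\Pi\ge\Delta(\mu)-C_1(t+1),
\]
where $C_1\ge1$ is absolute. As $\mu$ is spread, $\lambda\Delta(\mu)\le\kappa+2C_1(t+1)$. With $\alpha=1/(2C_1)$ this implies $\Delta(\mu*\mu)\le(1-\alpha\lambda)\Delta(\mu)+\kappa$. Now iterate.
\end{proof}

\begin{lemma}\label{lem:mix}
There is an absolute $C_0\ge2$ such that, if $\mu$ is $(\lambda,2)$-spread on $\F_2^m$ with $\lambda\le1/10$, then $\Delta(\mu^{*s})\le\lambda m+\lambda^{-C_0}$ for some positive integer $s\le\lambda^{-C_0}$.
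\end{lemma}

\begin{proof}
Let $j_0=\lceil10/\alpha\rceil$, and let $\nu$ be $(\lambda',\kappa)$-spread with $\lambda'\le1/10$ and $\kappa\ge2$. Then $(1-\alpha\lambda')^{j_0}\le1-4\lambda'$. Apply Lemma~\ref{lem:flatten} to the image $\bar\nu$ of $\nu$ in a quotient of dimension $m'$. This gives
\[
 \|\bar\nu^{*2^{j_0}}\|_\infty\le\|\bar\nu^{*2^{j_0}}\|_2\le2^{j_0\kappa-2\lambda'm'}.
\]
Thus $\nu^{*2^{j_0}}$ is $(2\lambda',j_0\kappa)$-spread. After at most $\log_2(1/\lambda)$ repetitions, we obtain a $(\frac1{10},\kappa_1)$-spread power $\mu^{*s_1}$ with $s_1,\kappa_1\le\lambda^{-O(1)}$. Finally apply Lemma~\ref{lem:flatten} to this power with $j=\lceil10\alpha^{-1}\log(1/\lambda)\rceil$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectrum}]
Let $S$ be the set to be counted. Put $t=\lceil(2C_X/\eps)^q\rceil$ and $\Sigma=\{\xi:|\hat\mu(\xi)|\ge2^{-t}\}$. Lemma~\ref{lem:mix} gives $2^{-2st}|\Sigma|\le2^{\lambda m+\lambda^{-C_0}}$, so it suffices to prove that $|S|\le2^t|\Sigma|$.

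If this fails, choose $\xi_1,\dots,\xi_t\in S$ successively with $\xi_i\notin\Sigma+\operatorname{span}(\xi_1,\dots,\xi_{i-1})$. No nonempty subsum lies in $\Sigma$. By Fourier inversion, the law of $(\chi_{\xi_i})_{i\le t}$ under $\mu$ is at most twice the uniform law on $\{\pm1\}^t$. Let $x_i^*$ be unit functionals norming the corresponding $t$ coefficients. By \eqref{eq:type},
\[
 t\eps<\sum_z\mu(z)\Big|\sum_ix_i^*\chi_{\xi_i}(z)\Big|\le2C_Xt^{1-1/q}\le t\eps,
\]
a contradiction.
\end{proof}

\section{The increment lemma}\label{sec:increment}

The following estimate is the core of the paper. The trivial bound for its left side is $2n$. The frequency $\Xi$ may depend on the whole sample point, but not on $k$.

\begin{proposition}\label{prop:increment}
There is an absolute $c_1>0$ such that, for every system of rank $n$ with filtration $\cF_0\subseteq\dots\subseteq\cF_n$ and every random variable $\Xi:\Omega\to G$,
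\[
 \sum_{k=1}^n\E|M_k^\Xi-M_{k-1}^\Xi|\le C\varphi_{c_1}(n).
\]
\end{proposition}

We first cut the atoms of $\cF_k$ into pieces on which $Z$ is spread, so that few frequencies matter on each piece. By asking a small number of questions about $\Xi$, we then build a subspace on which $\Xi$ is known. Finally we show that the filtration reveals little about $Z$ modulo that subspace.

We may assume that $n$ is large in terms of $X$. Put
\begin{gather*}
 \lambda=n^{-1/(2C_0)},\qquad d=\lceil2\lambda n\rceil,\qquad\ell=\lfloor c_2\sqrt{\log n}\rfloor,\qquad J=200\ell,\\
 \eps=2^{-\ell},\qquad\eta=1200^{-\ell},\qquad D_j=\eta^{8j}n,\qquad h_j=\eta^{-8j-2}\quad(0\le j\le J).
\end{gather*}
Here the absolute constant $c_2>0$ is so small that $h_J\le\lambda^{-1/2}$. Then $h_1+\dots+h_j\le2h_j$, and for large $n$,
\begin{equation}\label{eq:parameters}
\begin{gathered}
 J\eta\le\eps,\qquad\binom J\ell\eta\le\eps,\qquad(3/4)^{J-\ell}\le\eta^6,\\
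 \eta^6D_J\ge2,\qquad\lambda+dh_J/n\le\eta^{2q}.
\end{gathered}
\end{equation}
It suffices to bound the sum in the proposition by $C\eps n$.

Choose $k$ uniformly in $\{1,\dots,n\}$ and $x\in\Omega$ according to $\Pb$. Then choose $y$ according to $\Pb$ conditioned on the $\cF_k$-atom of $x$. We write $\Q$ both for the law of the triple $(k,x,y)$ and for its expectation. Given $k$ and the atom, $x$ and $y$ are independent.

\begin{lemma}\label{lem:pieces}
There are a filtration $\cG_k\supseteq\cF_k$ and $\cG_k$-measurable subspaces $B_0\supseteq\dots\supseteq B_n$ of $G$ with these properties.
\begin{enumerate}
\item On each atom of $\cG_k$, the variable $Z$ lies in one coset of $B_k$, and its conditional law is $(\lambda,2)$-spread in that coset.
\item At each point, $B_k\ne B_{k-1}$ for at most $\lambda n$ values of $k$.
\item With $Y_k^\xi=\E(U\chi_\xi(Z)|\cG_k)$,
\[
 \frac1n\sum_{k=1}^n\E|M_k^\Xi-M_{k-1}^\Xi|\le\sqrt{2\lambda}+\Q\,\big|Y_k^{\Xi(x)}(y)-Y_{k-1}^{\Xi(x)}(y)\big|.
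\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each atom will carry an affine subspace containing its values of $Z$. Let $\cG_{-1}$ be trivial and carry $G$. At time $k$, start from the atoms of $\cF_k\vee\cG_{k-1}$ with their inherited subspaces.

Suppose that the law of $Z$ on an atom is not $(\lambda,2)$-spread in its subspace $\Pi$. Then some $\Pi'\subset\Pi$ of codimension $m$ has conditional probability $p>2^{2-\lambda m}$. Split off the part where $Z\in\Pi'$ and give it the subspace $\Pi'$. The rest, if nonempty, keeps $\Pi$. Each such move splits an atom or lowers a dimension, so the process ends. It defines $\cG_k$, and $B_k$ is the direction of the attached subspace. This proves (1), and (2) follows from $m>2/\lambda$.

A split has entropy at most $p\log_2(e/p)\le\lambda pm$, which is $\lambda$ times the mean loss of dimension on the atom. So, if $\theta_k$ denotes the atom of $\cG_k$,
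\[
 \sum_{k=0}^n\E\Ent(\theta_k|\cF_k\vee\cG_{k-1})\le\lambda n.
\]
Let $\delta_k$ be the distance in Lemma~\ref{lem:transfer} for $\theta_{k-1}$ and $\cF_{k-1}\subseteq\cF_k$. The chain rule gives
\[
 \E\Ent(\theta_k|\cF_k)=\E\Ent(\theta_{k-1}|\cF_k)+\E\Ent(\theta_k|\cF_k\vee\cG_{k-1}).
\]
Summing \eqref{eq:pinsker} now yields $\sum_k\E\delta_k^2\le2\lambda n$. By \eqref{eq:transfer} with $\cB'=\cG_k$,
\[
 |M_k^\xi-M_{k-1}^\xi|\le\delta_k+\E\big(|Y_k^\xi-Y_{k-1}^\xi|\,\big|\,\cF_k\big)
\]
for all $\xi$, and (3) follows.
\end{proof}

An atom $b$ of $\cG_k$, $k\ge1$, is called a \emph{piece of time $k$}, and $B_b$ is the value of $B_k$ on it. A frequency $\xi$ is \emph{active} for $b$ if $|Y_k^\xi-Y_{k-1}^\xi|>2\eps$ on $b$. In that case $|Y_k^\xi|$ or $|Y_{k-1}^\xi|$ exceeds $\eps$. Apply Proposition~\ref{prop:spectrum} at both times, with $u$ the conditional mean of $U$ given $Z$ on the atom. Since $\lambda^{-C_0}=n^{1/2}$ and $\lambda n\ge n^{3/4}$, we find that
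\begin{equation}\label{eq:list}
 \text{the active characters have at most $2^d$ distinct restrictions to $B_b$.}
\end{equation}
The piece of a triple $(k,x,y)$ is the piece of time $k$ containing $y$. The triple is active if $\Xi(x)$ is active for this piece. By Lemma~\ref{lem:pieces}(3), it remains to prove that
\begin{equation}\label{eq:goal}
 \Q(\text{active})\le C\eps.
\end{equation}

A \emph{search} with parameters $(D,h)$ is the following procedure, run at each $x\in\Omega$. It keeps a subspace $V$, initially zero, and a \emph{record} of answers, initially empty. For $k=1,\dots,n$ in turn, it looks among the pieces of time $k$ in the $\cF_k$-atom of $x$ for one with
\begin{equation}\label{eq:search}
 \dim\big(B_b/(B_b\cap V)\big)>D,\qquad\Pb(\Xi\text{ is active for }b\mid\cF_k,\text{ record})\ge\eta.
\end{equation}
Suppose there is one and the record has fewer than $h$ entries. The search takes the first such piece in a fixed order, asks whether $\Xi(x)$ is active for it, and records the answer. If the answer is positive, it replaces $V$ by $V+B_b$. Then it looks again. When it cannot ask a question, it passes to the next time.

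The conditioning in \eqref{eq:search} is on the set of points in the atom at which the search holds the present record at some moment of time $k$. This set is determined by the earlier stages. The atom and the record together determine the whole past of the search.

Run $J$ separate searches, with parameters $(D_j,h_j)$ for $1\le j\le J$. Let $V_j(k)$ and $T_j(k)$ be the subspace and the record at the end of time $k$, and put
\[
 \cT_j(k)=\cF_k\vee T_1(k)\vee\dots\vee T_j(k),\qquad 0\le j\le J.
\]
At a point $x$, a piece $b$ of time $k$ in the $\cF_k$-atom of $x$ is called
\begin{align*}
 \text{\emph{$j$-good}}\quad&\text{if }\dim\big(B_b/(B_b\cap V_j(k))\big)\le D_j,\\
 \text{\emph{$j$-likely}}\quad&\text{if }\pi_j:=\Pb(b\text{ is $j$-good}\mid\cT_{j-1}(k))\ge\tfrac12.
\end{align*}
We apply the same words to a triple, using its piece and its point $x$.

\begin{lemma}\label{lem:likely}
Outside a set of $\Q$-measure at most $3\eps$, every active triple is $j$-likely for at least $J-\ell$ values of $j$.
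\end{lemma}

\begin{proof}
The $j$th search receives at most $n/D_j=\eta^2h_j$ positive answers. Each answer is positive with conditional probability at least $\eta$. So the expected length of the record is at most $\eta h_j$, and it reaches $h_j$ with probability at most $\eta$. If it has not done so by the end of time $k$, then no piece satisfies \eqref{eq:search} at that moment. The conditional independence of $x$ and $y$ gives
\[
 \Q(\text{active and not $j$-good})\le2\eta.
\]
For a fixed piece, the product $\prod_{j=1}^J1_{\{j\text{-good}\}}/\pi_j$ has mean at most one given $\cF_k$; here $0/0=0$. To see this, condition successively on $\cT_{J-1}(k),\dots,\cT_0(k)$. The product exceeds $2^\ell$ if the piece is $j$-good for all $j$ but fails to be $j$-likely for more than $\ell$ values of $j$. The exceptional measure is thus at most $2J\eta+2^{-\ell}\le3\eps$.
\end{proof}

Fix a set $\Gamma=\{j_1<\dots<j_R\}\subseteq\{1,\dots,J\}$ with $R=J-\ell$. Call a triple \emph{$\Gamma$-active} if it is active and $j$-likely for all $j\in\Gamma$. Put
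\[
 D_i'=2D_{j_i}\quad(1\le i\le R),\qquad D_{R+1}'=\eta^6D_J.
\]
At each $x$ we construct a flag
\[
 G=W_0\supseteq W_1\supseteq\dots\supseteq W_{R+1},
\]
whose members grow with time, starting from $W_1=\dots=W_{R+1}=0$. At time $k$, after the $J$ searches have finished that time, we treat the levels $i=1,\dots,R+1$ in order.

\emph{Level $i\le R$.} As long as there is a $j_i$-likely piece $b$ of time $k$ for which $S=B_b\cap W_{i-1}$ satisfies $\dim(S/(S\cap W_i))>D_i'$, take the first one. Add $S$ to $W_i$, and add $S\cap V_{j_i}(k)$ to each of $W_{i+1},\dots,W_{R+1}$. This is one \emph{step} of level $i$.

\emph{Level $R+1$.} Run time $k$ of one further search, with parameters $(D_{R+1}',h_J)$. In this search $V$ is $W_{R+1}$, the space $B_b$ is replaced by $B_b\cap W_R$, and the conditioning in \eqref{eq:search} also includes $\cT_J(k)$. A step of this level is a positive answer.

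These operations preserve the inclusions. Let $W_i(k)$ be the value at the end of time $k$. Three features of the construction will be used.
\begin{enumerate}
\item[(F1)] For $i\le R$, the space $W_i(k)$ and the steps of level $i$ up to time $k$ are determined by $\cT_{j_i-1}(k)$.
\item[(F2)] There are at most $n/D_i'\le h_{j_i}$ steps of level $i\le R$, and at most $h_J$ of level $R+1$. The space $W_i$ changes only in steps of level at most $i$.
\item[(F3)] $W_{R+1}(k)$ lies in the sum of the spaces $B_b$ over the pieces that have received a positive answer, in any of the $J+1$ searches, by the end of time $k$.
\end{enumerate}
Say that a piece of time $k$ is \emph{thin at level $i$} if
\begin{equation}\label{eq:thin}
 \dim\big((B_k\cap W_{i-1}(k))/(B_k\cap W_i(k))\big)\le D_i'.
\end{equation}

\begin{lemma}\label{lem:flag}
Outside a set of $\Q$-measure at most $2\eta$, the piece of every $\Gamma$-active triple is thin at all levels $1,\dots,R+1$.
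\end{lemma}

\begin{proof}
For $i\le R$ thinness holds by construction. The issue is whether the last search fills its record.

Let $I_i$ be the total increase of $\dim W_i$ in the steps of level $i$. Then $I_1\le n$. For $i\le R$, let $I_i'$ be the sum over those steps of
\[
 \dim\big((S\cap V_{j_i}(k)+W_i)/W_i\big),
\]
with $W_i$ taken just before the step. We claim that
\begin{equation}\label{eq:decay}
 I_{i+1}\le I_i-I_i'.
\end{equation}
Follow the nonnegative quantity $\dim W_i-\dim W_{i+1}$, which starts at zero. A step of level less than $i$ adds the same subspace to both spaces. The smaller space gains at least as much as the larger, so the quantity does not increase. For the same reason, the steps of level $i$ increase it by at most $I_i-I_i'$ in total. The steps of level $i+1$ decrease it by $I_{i+1}$, and the remaining steps do not affect it. This proves \eqref{eq:decay}.

Consider a step of level $i\le R$. It contributes more than $2D_{j_i}$ to $I_i$. If its piece is $j_i$-good, then $S\cap V_{j_i}(k)$ has codimension at most $D_{j_i}$ in $S$, so the step contributes at least half as much to $I_i'$. By (F1), the step and its contribution to $I_i$ are determined by $\cT_{j_i-1}(k)$. Given this $\sigma$-algebra, the piece is $j_i$-good with probability at least $\frac12$. Hence $\E I_i'\ge\frac14\E I_i$, and \eqref{eq:decay} gives
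\[
 \E I_{R+1}\le(3/4)^Rn\le\eta^6n.
\]
The expected number of positive answers in the last search is therefore at most $\eta^6n/D_{R+1}'=\eta^2h_J$. As in the proof of Lemma~\ref{lem:likely}, its record fills with probability at most $\eta$. The active triples for which it has not filled, and whose piece is not thin at level $R+1$, have measure at most $\eta$.
\end{proof}

The flag depends on $\Xi$, so it is not adapted to $(\cF_k)$. We handle this by taking a maximum over all possible answers, using the next lemma.

\begin{lemma}\label{lem:union}
For each $t$ in a finite set $\mathbf T$, let $a_k^t,\Phi_k^t\in[0,1]$ and $v_k^t\in\{0,1\}$ be $\cF_k$-measurable. Suppose that $\sum_kv_k^t\le h$ and
\begin{equation}\label{eq:potential}
 \E(a_k^t+\Phi_k^t-v_k^t\mid\cF_{k-1})\le\Phi_{k-1}^t.
\end{equation}
Then $\E\max_t\sum_ka_k^t\le4(1+h+\log\#\mathbf T)$.
\end{lemma}

\begin{proof}
Omit $t$. Since $e^{a/4}\le1+a/3$ on $[0,1]$, and $u/e\le u-1$ for $u\ge2$,
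\[
 (2+\Phi_k)e^{a_k/4-v_k}\le2+\Phi_k+a_k-v_k.
\]
So $(2+\Phi_k)\exp\sum_{l\le k}(a_l/4-v_l)$ is a supermartingale, and $\E\exp(\frac14\sum_ka_k)\le\frac32e^h$. Sum over $t$ and apply Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:Gamma}
For every $\Gamma$ as above, $\Q(\Gamma\text{-active})\le C\eta$.
\end{lemma}

\begin{proof}
A \emph{script} is a choice of answer strings of full length for the $J+1$ searches, in which each positive answer comes with a number in $\{1,\dots,2^d\}$. That number is read as a position in the list \eqref{eq:list} of the piece concerned. The strings have total length at most $3h_J$.

Given a script, run the entire construction with its answers in place of the true ones. Keep the same rules, taking conditional probabilities on null events to be zero. The spaces $W_i(k)$ are then $\cF_k$-measurable, and (F2) still holds. Let $\zeta_k$ be the first element of $G$ whose character has all the restrictions prescribed by the end of time $k$, or $0$ if there is none.

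Each $x$ has a true script $t(x)$, obtained by padding its actual answers. On the $\cF_k$-atom of $x$, this script reproduces the actual construction at $x$ up to time $k$. By (F3), the characters of $\zeta_k$ and $\Xi(x)$ then agree on $W_{R+1}(k)$.

\emph{Splitting an increment.} Fix a script and $k\ge1$. For $0\le i\le R+1$, let $\theta^i$ be the random coset $Z+W_i(k-1)$, and put
\[
 \cA^i=\cG_{k-1}\vee\theta^i,\qquad\cB^i=\cG_k\vee\theta^i.
\]
For $i\ge1$, let $\delta_k^i$ be the distance in Lemma~\ref{lem:transfer} for $\theta^i$ and $\cA^{i-1}\subseteq\cB^{i-1}$. Also let
\[
 \delta_k^*=\big|\E(U\chi_{\zeta_{k-1}}(Z)|\cB^{R+1})-\E(U\chi_{\zeta_{k-1}}(Z)|\cA^{R+1})\big|.
\]
Consider an atom of $\cF_{k-1}$ on which the characters of $\xi$ and $\zeta_{k-1}$ agree on $W_{R+1}(k-1)$. There $\chi_{\xi+\zeta_{k-1}}(Z)$ is a function of $\theta^{R+1}$. Applying \eqref{eq:transfer} $R+1$ times gives, on that atom,
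\begin{equation}\label{eq:chain}
 |Y_k^\xi-Y_{k-1}^\xi|\le\E\Big(\sum_{i=1}^{R+1}\delta_k^i+\delta_k^*\,\Big|\,\cG_k\Big).
\end{equation}
Let $\iota_k^i$ be the indicator of \eqref{eq:thin}. Under $\Q$, these quantities are formed with the script $t(x)$ and evaluated at $y$.

\emph{The terms $\delta_k^i$.} Fix $i$ and a script. Define
\[
 \phi_k=\iota_k^i\Ent\big(Z+W_i(k)\,\big|\,\cG_k\vee(Z+W_{i-1}(k))\big)+(1-\iota_k^i)D_i'.
\]
Under the displayed conditioning, $Z$ lies in one coset of $B_k\cap W_{i-1}(k)$. So \eqref{eq:thin} gives $0\le\phi_k\le D_i'$. Put
\[
 \phi_k'=\iota_{k-1}^i\Ent(\theta^i|\cB^{i-1})+(1-\iota_{k-1}^i)D_i'.
\]
By \eqref{eq:pinsker},
\[
 \E\big(\tfrac12\iota_{k-1}^i(\delta_k^i)^2+\phi_k'\,\big|\,\cA^{i-1}\big)\le\phi_{k-1}.
\]
Let $v_k$ be the indicator of $W_{i-1}(k)\ne W_{i-1}(k-1)$. Where $v_k=0$, we have $\iota_k^i\ge\iota_{k-1}^i$, because $B_k$ decreases and $W_i(k)$ increases. Moreover, passing to cosets of the larger space $W_i(k)$ does not increase entropy. Thus $\phi_k\le\phi_k'+D_i'v_k$ everywhere. It follows that \eqref{eq:potential} holds with
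\[
 \Phi_k=\frac{\E(\phi_k|\cF_k)}{D_i'},\qquad a_k=\frac{\E(\iota_{k-1}^i(\delta_k^i)^2|\cF_k)}{2D_i'}\le1.
\]

For $i\le R$, these processes depend only on the yes/no answers of the searches $j<j_i$. There are at most $2^{2h_{j_i-1}}$ choices of these, and $\sum_kv_k\le2h_{j_i-1}$ by (F2). For $i=R+1$, there are at most $2^{3h_J}$ choices of yes/no answers, and $\sum_kv_k\le2h_J$. Bounding the true script by the maximum in Lemma~\ref{lem:union}, we obtain
\begin{equation}\label{eq:flow}
 \Q\big[\iota_{k-1}^i(\delta_k^i)^2\big]\le
 \begin{cases}
 CD_i'h_{j_i-1}/n\le C\eta^6,&i\le R,\\
 CD_{R+1}'h_J/n=C\eta^4,&i=R+1.
 \end{cases}
\end{equation}

\emph{The term $\delta_k^*$.} Fix a script. For each $k$, consider the martingale
\[
 m_l^{(k)}=\E\big(U\chi_{\zeta_k}(Z)\,\big|\,\cG_l\vee(Z+W_{R+1}(k))\big),\qquad k\le l\le n,
\]
which is bounded by one. Put
\[
 \Phi_k=c_X\E\Big(\sum_{l>k}|m_l^{(k)}-m_{l-1}^{(k)}|^q\,\Big|\,\cF_k\Big),\qquad a_k=c_X\E\big((\delta_k^*)^q\,\big|\,\cF_k\big).
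\]
By \eqref{eq:cotype} on each atom, both lie in $[0,1]$ if $c_X>0$ is small enough. Let $v_k$ indicate that $(\zeta_k,W_{R+1}(k))$ differs from its value at time $k-1$. Then $\sum_kv_k\le5h_J$.

We have $\delta_k^*=|m_k^{(k-1)}-m_{k-1}^{(k-1)}|$. Where $v_k=0$, we also have $m_l^{(k)}=m_l^{(k-1)}$ for all $l\ge k$. These two facts give \eqref{eq:potential}. There are at most $(2^d+1)^{3h_J}$ scripts, so Lemma~\ref{lem:union} and \eqref{eq:parameters} give
\begin{equation}\label{eq:vector}
 \Q\big[(\delta_k^*)^q\big]\le Cdh_J/n\le C\eta^{2q}.
\end{equation}

\emph{Conclusion.} Call a $\Gamma$-active triple \emph{regular} if its piece is thin at all levels, $B_k(y)=B_{k-1}(y)$, and the flag at $x$ does not change at time $k$. By Lemma~\ref{lem:flag}, Lemma~\ref{lem:pieces}(2) and (F2), the other $\Gamma$-active triples have measure at most
\[
 2\eta+\lambda+3h_J/n\le C\eta.
\]
On the piece of a regular triple, all $\iota_{k-1}^i$ equal one. Also \eqref{eq:chain} holds there with $\xi=\Xi(x)$, and its left side exceeds $2\eps$. Regularity depends on $y$ only through its piece. Hence \eqref{eq:flow}, \eqref{eq:vector} and H\"older's inequality give
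\[
 2\eps\,\Q(\text{regular})\le\sum_{i=1}^{R+1}\Q[\iota_{k-1}^i\delta_k^i]+\Q[\delta_k^*]\le C(J\eta^3+\eta^2)\le C\eps\eta.\qedhere
\]
\end{proof}

Lemmas~\ref{lem:likely} and \ref{lem:Gamma} give
\[
 \Q(\text{active})\le3\eps+C\binom J\ell\eta\le C\eps.
\]
This is \eqref{eq:goal}, and Proposition~\ref{prop:increment} follows with $c_1=c_2\log2$.

\section{The jump lemma}

For a finite sequence $M=(M_k)$ in $X$, let $\cN_\sigma(M)$ be the largest $\nu$ for which there are $k_0<\dots<k_\nu$ with $|M_{k_i}-M_{k_{i-1}}|>\sigma$ for all $i$. The filtration may now have any length.

\begin{proposition}\label{prop:jump}
For every system of rank $n$ and every $0<\sigma\le1$,
\[
 \E\max_{\xi\in G}\cN_\sigma(M^\xi)\le C\sigma^{-q-1}\varphi_{c_1}(n).
\]
\end{proposition}

\begin{proof}
Put $\rho_0=0$. Let $\rho_i$ be the first $k>\rho_{i-1}$ with
\[
 \max_\xi|M_k^\xi-M_{\rho_{i-1}}^\xi|>\sigma/4,
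\]
or $\infty$ if there is none. As an index, $\infty$ stands for the last time. Let $\Lambda$ be the number of finite $\rho_i$ with $i\ge1$. Every $M_k^\xi$ is within $\sigma/4$ of its value at the last $\rho_i\le k$, so
\begin{equation}\label{eq:grid}
 \cN_\sigma(M^\xi)\le\frac2\sigma\sum_{i\ge1}|M_{\rho_i}^\xi-M_{\rho_{i-1}}^\xi|.
\end{equation}
Let $m_i=\E(U|\cF_{\rho_i}\vee Z)$, and let $\delta_i\le2$ be the distance in Lemma~\ref{lem:transfer} for $Z$ and $\cF_{\rho_{i-1}}\subseteq\cF_{\rho_i}$. By \eqref{eq:transfer},
\[
 \max_\xi|M_{\rho_i}^\xi-M_{\rho_{i-1}}^\xi|\le\delta_i+\E\big(|m_i-m_{i-1}|\,\big|\,\cF_{\rho_i}\big).
\]
We have $\sum_i\E\delta_i^2\le2n$ by \eqref{eq:pinsker}, and $\sum_i\E|m_i-m_{i-1}|^q\le C$ by \eqref{eq:cotype}. Therefore $\E\Lambda\le C\sigma^{-q}n$.

Let $\Xi$ maximize the right side of \eqref{eq:grid} at each point. Group the indices into blocks $jn<i\le(j+1)n$. The $j$th block contributes nothing unless $\Lambda\ge jn$. On each atom of $\cF_{\rho_{jn}}$ in that event, apply Proposition~\ref{prop:increment} to the filtration $(\cF_{\rho_{jn+k}})_{k=0}^n$. The sum in \eqref{eq:grid}, at $\xi=\Xi$, then has expectation at most
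\[
 C\varphi_{c_1}(n)\sum_{j\ge0}\Pb(\Lambda\ge jn)\le C\sigma^{-q}\varphi_{c_1}(n).\qedhere
\]
\end{proof}

\section{The rank lemma}\label{sec:rank}

We return to Walsh series. In this section and the next, $H\ge1$ and
\begin{equation}\label{eq:normal}
 f\text{ is $\cD_L$-measurable},\qquad\|f\|_1\le1,\qquad\|f\|_\infty\le2^H.
\end{equation}
All frequencies are less than $2^L$ and are identified with their digit vectors in $\F_2^L$. No constant depends on $L$.

\begin{proposition}\label{prop:rank}
Let $0<\sigma\le1$. There are a set $\Omega_0\subseteq[0,1)$ with $|\Omega_0|\ge7/8$ and a function $\cN\ge0$ with
\[
 \int_0^1\cN\le C\sigma^{-2q-2}\varphi_{c_1}(H),
\]
such that for all $x\in\Omega_0$, $N<2^L$ and $k_0\le L$ we have $|F_{k_0}^N(x)|\le16$ and
\[
 |F_{k_0}^N(x)|>\sigma\quad\Longrightarrow\quad\cN_\sigma\big((F_k^N(x))_{k_0\le k\le L}\big)\le\cN(x).
\]
\end{proposition}

Put $t=\lceil(64C_X/\sigma)^q\rceil$ and $n=t\lceil64H/\sigma\rceil$, so that $H\le n\le C\sigma^{-q-1}H$. At each $x$ we form a list $\gamma_1,\gamma_2,\dots$ of at most $n$ frequencies. For $k=0,\dots,L$ in turn, and as long as there is room, append the least $\gamma$ with $|F_k^\gamma(x)|>\sigma$ that is not in the span of the present list and the frequencies less than $2^k$. Let $\Lambda(x)\le n$ be the final length.

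\begin{lemma}\label{lem:chang}
We have $\int_0^1\Lambda\le n/16$.
\end{lemma}

\begin{proof}
Let $k_i$ be the time at which $\gamma_i$ is appended, with $k_i=L$ if $i>\Lambda$. These are stopping times. Choose $\cD_{k_i}$-measurable unit functionals $x_i^*$ norming $F_{k_i}^{\gamma_i}$. Put $g_i=x_i^*w_{\gamma_i}$ for $i\le\Lambda$, and $g_i=0$ otherwise. With $g=g_1+\dots+g_n$,
\[
 \sigma\int\Lambda\le\int|f||g|.
\]
Conditioning on $\cD_{k_i}$ and $w_{\gamma_1},\dots,w_{\gamma_{i-1}}$ confines the digits of $x$ to an affine subspace. If $i\le\Lambda$, then $w_{\gamma_i}$ is not constant on it and so has mean zero. Thus the $g_i$ are martingale differences.

Split them into $n/t$ blocks of length $t$. A block sum $g'$ has $|g'|\le t$. By \eqref{eq:type}, the conditional mean of $e^{|g'|/t}$ given the past is at most $1+2C_Xt^{-1/q}$. Hence
\[
 \log\int e^{|g|/t}\le2C_Xnt^{-1-1/q}.
\]
Jensen's inequality for the probability density $|f|/\|f\|_1$ gives
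\[
 \int|f||g|\le t\Big(H+1+\log\int e^{|g|/t}\Big)\le2tH+2C_Xnt^{-1/q}\le\frac{\sigma n}{16}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Let $\tau'$ be the first $k$ with $\E_k|f|>16$, and let $\tau=\min(\tau',L)$. Then $\E_\tau|f|\le32$. By the maximal inequality and Lemma~\ref{lem:chang}, the set
\[
 \Omega_0=\{\tau'=\infty,\ \Lambda<n\}
\]
has measure at least $7/8$. All $|F_k^N|$ are at most $16$ on it.

Define a system of rank $n$ on the atoms of $\cD_L$, discarding null atoms, by
\[
 w=|f|+32-\E_\tau|f|,\qquad d\Pb=\frac w{32}\,dx,\qquad U=\frac fw,\qquad\cF_k=\cD_{k\wedge\tau}.
\]
Define $Z$ by $(-1)^{Z_i}=w_{\gamma_i}$ for $i\le\Lambda$, and $Z_i=0$ otherwise. Since $\E_\tau w=32$, the measure $\Pb$ agrees with Lebesgue measure on $\cD_\tau$, and
\[
 32M_k^\xi=\E_{k\wedge\tau}\big(f\chi_\xi(Z)\big).
\]
Put $\cN=\max_\xi\cN_{\sigma/32}(M^\xi)$. This function is $\cD_\tau$-measurable, so Proposition~\ref{prop:jump} gives the stated bound for its integral.

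Suppose that $x\in\Omega_0$ and $|F_{k_0}^N(x)|>\sigma$. The list at $x$ never fills. So $N$ is a sum of entries present at the end of time $k_0$ and a frequency less than $2^{k_0}$. Those entries are constant on the $\cD_{k_0}$-atom of $x$. On that atom we therefore have $w_N=\pm\chi_\xi(Z)$, with a fixed $\xi$ and a fixed sign. Thus $F_k^N(x)=\pm32M_k^\xi(x)$ for $k_0\le k\le L$.
\end{proof}

\section{The tree lemma}

\begin{proposition}\label{prop:tree}
Let $c_3=c_1/(2q+3)$. Every $f$ as in \eqref{eq:normal} satisfies
\[
 \Big|\Big\{\max_{N<2^L}|S_Nf|>C\varphi_{c_3}(H)\Big\}\Big|\le\frac14.
\]
\end{proposition}

\begin{lemma}\label{lem:block}
Let $(F_k)_{k\le L}$ be a dyadic martingale, $\epsilon_k\in\{0,1\}$, $s>0$, and $\rho\le L$ a stopping time. Let $\rho'$ be the first $k>\rho$ with $|F_k-F_\rho|>s$, or $L+1$ if there is none. There is a $\cD_{\rho'\wedge L}$-measurable $Y\ge0$ such that $\E(e^Y|\cD_\rho)\le e$ and
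\[
 \max_{\rho\le a\le b<\rho'}\Big|\sum_{a<k\le b}\epsilon_k\,dF_k\Big|\le CsY.
\]
\end{lemma}

\begin{proof}
For a dyadic martingale, $|dF_k|$ is $\cD_{k-1}$-measurable. So keeping only the differences with $\rho<k\le\rho'$ and $|dF_k|\le2s$ gives a martingale. It contains all differences with $\rho<k<\rho'$, and it is bounded by $3s$. Apply \eqref{eq:JN} on each atom of $\cD_\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Let $\sigma=e^{-c_3\sqrt{\log H}}$, and take $\Omega_0$ and $\cN$ from Proposition~\ref{prop:rank}. We consider only tiles in $[0,1)\times[0,2^L)$. Put $s_i=2^{-i}\sigma$ for $i\ge0$, and let $\mathbf P_i$ consist of the maximal tiles among those with $s(P)>s_i$. They are pairwise disjoint, so \eqref{eq:bessel} gives
\begin{equation}\label{eq:count}
 \sum_{P\in\mathbf P_i}|I_P|\le C(2^H/s_i)^{q_1}.
\end{equation}
For each such $P$, write $|I_P|=2^{-k_P}$ and fix an integer $\gamma_P\in\omega_P$.

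We attach to $P\in\mathbf P_i$ a function $\cE_P\ge0$, supported on $I_P$, with $\int\cE_P\le|I_P|$. Apply Lemma~\ref{lem:block} on $I_P$ to $F^{\gamma_P}$, with $\epsilon_k=(\gamma_P)_{k-1}$, as follows.
\begin{itemize}
\item If $i\ge1$, take $\rho=k_P$ and $s=2s_{i-1}$, and put $\cE_P=e^{Y-1}$.
\item If $i=0$, take $s=\sigma$. Start at $\rho_0=k_P$ and restart at each exit time. This gives times $\rho_0<\dots<\rho_\nu\le L$ and variables $Y_0,\dots,Y_\nu$. Put $\cE_P=\exp\sum_{j=0}^\nu(Y_j-1)$. The bound for its integral follows by successive conditioning. On $I_P\cap\Omega_0$ we have $\nu\le\cN$.
\end{itemize}

Fix $x\in\Omega_0$ and $N<2^L$. Let $P_k$ be the tile containing $(x,N)$ with $|I_{P_k}|=2^{-k}$. Then
\[
 \size_k:=\max_{P'\ge P_k}s(P')
\]
is nondecreasing in $k$ and dominates $|F_k^N(x)|$. Indices with $\size_k=0$ contribute nothing to \eqref{eq:transform}. The others form the intervals of integers
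\[
 K_0=\{k:\size_k>\sigma\},\qquad K_i=\{k:s_i<\size_k\le s_{i-1}\}\quad(i\ge1).
\]
Consider a nonempty $K_i=[a,b]$. The term $k=a$ in \eqref{eq:transform}, if present, is at most $2s_{i-1}$ when $i\ge1$, and at most $32$ when $i=0$.

Choose $P\in\mathbf P_i$ with $P\ge P_a$. The digits of $N$ and $\gamma_P$ agree from position $a$ on. Therefore
\[
 \Big|\sum_{a<k\le b}N_{k-1}\,dF_k^N(x)\Big|=\Big|\sum_{a<k\le b}(\gamma_P)_{k-1}\,dF_k^{\gamma_P}(x)\Big|.
\]
If $i\ge1$, then $|F_k^{\gamma_P}(x)|\le\size_b\le s_{i-1}$ for $k_P\le k\le b$. So $b$ precedes the exit time, and the sum is at most $Cs_i(1+\log\cE_P(x))$. If $i=0$, remove the terms $k=\rho_1,\dots,\rho_\nu$, each of which is at most $32$. The remaining terms fall into the blocks of Lemma~\ref{lem:block}, and the sum is at most
\[
 32\nu+C\sigma\big(\nu+1+\log\cE_P(x)\big).
\]

Summing over $i$, we have on $\Omega_0$
\[
 \max_{N<2^L}|S_Nf|\le C(1+\cN)+C\sum_{i\ge0}s_i\log\Big(1+\sum_{P\in\mathbf P_i}\cE_P\Big).
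\]
By Jensen's inequality and \eqref{eq:count}, the $i$th logarithm has integral at most $C(H+\log(1/s_i))$. Consequently,
\[
 \int_{\Omega_0}\max_{N<2^L}|S_Nf|\le C\big(1+\sigma H+\sigma^{-2q-2}\varphi_{c_1}(H)\big)\le C\varphi_{c_3}(H).
\]
Chebyshev's inequality and $|\Omega_0|\ge7/8$ finish the proof.
\end{proof}

\section{General $f$}

We first pass to a weak type estimate, by Stein's method of random translations \cite{Stein}.

\begin{lemma}\label{lem:weak}
If $H\ge1$, $\|f\|_1\le a$ and $\|f\|_\infty\le2^Ha$, then
\[
 \|S^*f\|_{L^{1,\infty}}\le Ca\,\varphi_{c_3}(H).
\]
\end{lemma}

\begin{proof}
We may take $a=1$. Since $S_Nf=S_N\E_Lf$ for $N\le2^L$, it suffices to treat $f$ as in \eqref{eq:normal} and the operator $S_L^*f=\max_{N<2^L}|S_Nf|$.

Suppose that $E=\{S_L^*f>A\}$ has positive measure, and let $m=\lceil1/|E|\rceil$. Put
\[
 g(x)=\frac1m\sum_{i=1}^m\pm f(x\oplus t_i),
\]
with independent random signs and independent uniform $t_i\in2^{-L}\{0,\dots,2^L-1\}$. Here $\oplus$ is digitwise addition modulo two. Every such $g$ satisfies \eqref{eq:normal}, and $S_N$ commutes with these translations.

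For a fixed $x$, some $x\oplus t_i$ lies in $E$ with probability at least $1-e^{-1}$. In that case $S_L^*g(x)>A/m$ for at least half of the choices of signs. Since $\frac12(1-e^{-1})>\frac14$, some $g$ has $|\{S_L^*g>A/m\}|>\frac14$. Proposition~\ref{prop:tree} forces $A/m\le C\varphi_{c_3}(H)$, and so $A|E|\le2C\varphi_{c_3}(H)$.
\end{proof}

If $f$ is bounded, then $f-\E_Lf$ is uniformly bounded and tends to zero in $L^1$. Lemma~\ref{lem:weak} shows that $S^*(f-\E_Lf)\to0$ in $L^{1,\infty}$. As $S_N\E_Lf=\E_Lf$ for $N\ge2^L$, it follows that $S_Nf\to f$ almost everywhere for bounded $f$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c=c_3/2=c_1/(4q+6)$. Write $f=\sum_{j\ge1}f_j$, where
\[
 f_1=f1_{\{|f|\le4\}},\qquad f_j=f1_{\{2^{2^{j-1}}<|f|\le2^{2^j}\}}\quad(j\ge2).
\]
Lemma~\ref{lem:weak} applies to $f_j$ with $a=\|f_j\|_1+2^{-2^j}$ and $H=2^{j+1}$. On the support of $f_j$, the quantity $\log(e+|f|)$ is comparable to $2^j$, so
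\[
 j^2\varphi_{c_3}(2^{j+1})\le C\varphi_c(\log(e+|f|))
\]
there. Hence
\begin{equation}\label{eq:layers}
 \sum_{j\ge1}j^2\|S^*f_j\|_{L^{1,\infty}}\le C\Big(1+\int_0^1\Psi_c(|f|)\Big).
\end{equation}
For nonnegative functions $g_j$, the set $\{\sum_jg_j>2A\}$ is contained in $\bigcup_j\{g_j>Aj^{-2}\}$. Therefore
\[
 \Big\|\sum_jg_j\Big\|_{L^{1,\infty}}\le2\sum_jj^2\|g_j\|_{L^{1,\infty}}.
\]
Together with \eqref{eq:layers}, this proves the maximal inequality. It also shows that $S^*(\sum_{j>m}f_j)\to0$ in $L^{1,\infty}$ as $m\to\infty$. The function $\sum_{j\le m}f_j$ is bounded, so almost everywhere
\[
 \limsup_{N\to\infty}|S_Nf-f|\le S^*\Big(\sum_{j>m}f_j\Big)+\Big|\sum_{j>m}f_j\Big|.
\]
The right side tends to zero in measure as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Let $\|f\|_1\le1$ and $L=2^j$. Since $\|\E_Lf\|_\infty\le2^L$, Lemma~\ref{lem:weak} gives
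\[
 \Big|\Big\{\max_{N\le2^L}|S_Nf|>j^2\varphi_{c_3}(2^j)\Big\}\Big|\le Cj^{-2}.
\]
By the Borel--Cantelli lemma, almost every point lies in only finitely many of these sets. For $2^{2^{j-1}}<N\le2^{2^j}$, we have $j^2\varphi_{c_3}(2^j)=o(\varphi_c(\log N))$.
\end{proof}

\end{document}
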